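\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{arule}{Rule}
\renewcommand{\thearule}{\Roman{arule}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\dd}{\mathsf d}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the finiteness of point vortex equilibria\\ on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, relative equilibria of point vortices are known to be finite in number for few vortices and for generic circulations. We prove that on every flat torus and every closed oriented hyperbolic surface they are finite for any number of vortices and any positive circulations. Equilibria remain finite for circulations of any signs outside an explicit exceptional set, and continua do occur in that set.
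\end{abstract}

\textbf{2020 Mathematics Subject Classification}: 76B47, 70F10, 30F30, 12H05.

\tableofcontents

\section{Introduction}

This paper is about the vortex form of Smale's sixth problem on closed surfaces. We adapt the method of complex singular sequences. Albouy and Kaloshin \cite{AK} introduced it for central configurations, and Yu and Zhu \cite{YZ} freed it, for four bodies, from every hypothesis on the signs and partial sums of the masses. We answer the finiteness question, for any number of vortices, on every closed oriented surface of constant curvature other than the sphere.

Let $X$ be a closed oriented surface of genus $g\ge1$, with a metric of constant curvature and area $V$. Its Green function $G$ and Robin function $R$ are defined by
\begin{gather*}
\Delta G(\cdot,p')=4\pi\,(V^{-1}-\delta_{p'}),\qquad \int_X G(\cdot,p')=0,\\
R(p)=\lim_{p'\to p}\big(G(p,p')+2\log\operatorname{dist}(p,p')\big).
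\end{gather*}
Up to a constant factor, vortices with nonzero real circulations $\Gamma_1,\dots,\Gamma_N$ at distinct points $p_1,\dots,p_N$ have the Hamiltonian \cite{BK}
\begin{equation}\label{eq:H}
H=\sum_{j<k}\Gamma_j\Gamma_k\,G(p_j,p_k)+\frac12\sum_k\Gamma_k^2\,R(p_k).
\end{equation}
An \emph{equilibrium} is a critical point of $H$. On a torus, equilibria are always counted modulo translations. Put $\Gamma=\sum_k\Gamma_k$. Unless $g=1$ and $\Gamma=0$, every relative equilibrium is an equilibrium: the isometry group is finite for $g\ge2$, and the center of vorticity is conserved for $g=1$. Equilibria on a torus with $\Gamma\neq0$ are the rigidly rotating vortex lattices with $N$ vortices per cell (cf.\ \cite{Aref,ON89}).

Smale \cite{Smale} asked whether the $N$-body problem has finitely many relative equilibria for every choice of positive masses. Hampton and Moeckel \cite{HM06} proved this for $N=4$. Albouy and Kaloshin proved it for $N=5$ outside a set of masses of codimension two, and recent preprints remove that set \cite{CT,LL,Tomar}. With a negative mass, Roberts \cite{Roberts} found a continuum for $N=5$. Yu and Zhu showed that there is none for $N=4$.

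The same question for vortices in the plane has been studied by O'Neil \cite{ON87}, for $N=4$ by Hampton and Moeckel \cite{HM09} and Yu \cite{Yu}, and for $N=5$ by Yu and Zhu \cite{YZ5}. For general $N$, Xue \cite{Xue} proved finiteness for Zariski-generic circulations. Less is known on closed surfaces. Lin and Wang \cite{LW} proved that the Green function of a flat torus has three or five critical points, which is the case $N=2$. Stremler and Aref \cite{SA} analyzed three vortices on a torus with $\Gamma=0$. On a hyperbolic surface even one vortex is a nontrivial problem, and Grotta Ragazzo \cite{GR} studied it on the Bolza surface. Existence theorems are given in \cite{ABF}. We know of no earlier finiteness theorem, on any surface, that covers all $N$ and all positive circulations.

The method of \cite{AK,YZ} runs as follows. The position $z_k$ of a body and its conjugate $w_k$ are treated as independent unknowns, so a real continuum becomes a complex curve. This curve cannot be compact, and therefore it carries a \emph{singular sequence}. The dominant terms of the $z$-equations and of the $w$-equations along the sequence must balance. This constrains the masses, and one shows that the constraints fail.

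On a closed surface the equations are no longer polynomial. Their complex curves of solutions need not be algebraic, so the method does not apply as it stands. We pass to the Zariski closure of the curve and control it with a lemma of Ax \cite{Ax}. For $g\geq2$ we follow the Lie algebra form of Ax's argument, due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. In the main case, what survives this step would give a nonconstant harmonic or subharmonic function on a compact variety, with no singularity available to it. Neither the signs nor the number of vortices matter here. The degenerate cases, which play the part of the vanishing total mass in \cite{YZ}, need a comparison of dominant terms along singular sequences.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a closed oriented surface of genus $g\ge1$ with a metric of constant curvature. For every $N$ and all positive circulations there are finitely many equilibria. More generally, this holds for all nonzero real circulations such that
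\[
c_k:=\Gamma+(g-1)\Gamma_k\neq0,\qquad k=1,\dots,N .
\]
\end{theorem}

On a torus the condition is just $\Gamma\ne0$, and the number of equilibria is bounded in terms of $N$ alone (Corollary \ref{cor:uniform}). Most of the remaining circulations also give finiteness, but not all of them.

\begin{theorem}\label{thm:exc}
Let $X$ be as above, and suppose that the nonzero real circulations $\Gamma_1,\dots,\Gamma_N$ admit infinitely many equilibria.
\begin{enumerate}
\item[(a)] If $g=1$, then $\Gamma=0$, and $\sum_{j<k,\ j,k\in J}\Gamma_j\Gamma_k=0$ for some set $J$ of at least two indices.
\item[(b)] If $g\ge2$, then $X$ carries a meromorphic function $f$ with only simple poles such that the circulations are proportional to the orders of $df$ at its zeros and poles. Thus, up to order and scale, they are
\[
(\underbrace{-2,\dots,-2}_{n},m_1,\dots,m_{N-n}),\quad m_j\in\{1,\dots,n-1\},\quad \sum_j m_j=2n+2g-2 .
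\]
In particular $N\ge3+\sqrt{8g}$.
\end{enumerate}
Continua exist in every genus $g\geq1$. There is one with $g=2$ and $N=7$.
\end{theorem}

So, for given $N$ and $g\ge2$, only finitely many ratios of circulations are exceptional. Up to six vortices on a hyperbolic surface have finitely many equilibria for \emph{any} nonzero circulations, and six is optimal. We do not decide which of the exceptional circulations carry a continuum on a given surface. Nor do we settle the plane or the sphere. There the equations are algebraic, and Ax's lemma gives no such restriction.

Section \ref{sec:pre} puts the equations in complex form. Section \ref{sec:rules} collects four rules, and Section \ref{sec:con} derives from them the constraints on a continuum. Theorem \ref{thm:main} is proved in Section \ref{sec:main} and Theorem \ref{thm:exc} in Section \ref{sec:exc}. Two computations with Green functions are left to the Appendix.

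\section{Preliminaries}\label{sec:pre}

We regard $X$ as a Riemann surface and write $\bar X$ for the conjugate Riemann surface. If $g=1$, then $X=\C/\Lambda$ and $\bar X=\C/\bar\Lambda$. If $g\ge2$, we scale the curvature to $-1$. Then $X=\Pi\backslash\mathbb H^+$ and $\bar X=\Pi\backslash\mathbb H^-$, where $\mathbb H^\pm$ are the two half-planes and $\Pi\subset PSL_2(\R)$ is cocompact. The coordinates on the universal covers of $X$ and $\bar X$ are called $z$ and $w$.

\begin{definition}[Normalized equilibrium, continuum]
If $g=1$, an equilibrium is normalized when $p_N=0$. If $g\ge2$, every equilibrium is normalized. A continuum is a nonconstant real analytic arc $t\mapsto(p_1(t),\dots,p_N(t))$ of normalized equilibria, defined near $t=0$.
\end{definition}

\begin{lemma}\label{lem:arc}
If there are infinitely many normalized equilibria, then there is a continuum.
\end{lemma}

\begin{proof}
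By elliptic regularity on $X\times X$, the function $G$ is real analytic off the diagonal, and $G+\log|z-z'|^2$ is real analytic near it. Near a point of $X^N$, multiply the equations $\partial H/\partial z_k=0$ by the product of the differences $z_j-z_l$ that vanish at that point. They become real analytic. So the normalized equilibria form a semianalytic subset of the compact manifold $X^N$. If it is infinite, it has an accumulation point $p^*$, possibly a collision. The curve selection lemma \cite{Loj} gives an analytic arc which starts at $p^*$ and afterwards consists of normalized equilibria different from $p^*$. Shift its parameter.
\end{proof}

\subsection{Complex equilibria}

Let $\cM$ be the field of germs at $0$ of meromorphic functions of the complex variable $t$. A complex-valued real analytic function of real $t$ defines an element of $\cM$. For $f\in\cM$ put $\bar f(t)=\overline{f(\bar t)}$. Lifting a continuum to the universal cover gives elements $z_k$ and $w_k=\bar z_k$ of $\cM$. They define a germ of holomorphic curve in $X^N\times\bar X^N$, the \emph{complex continuum}.

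\begin{definition}[Singular sequence]
A singular sequence in a complex analytic space is a sequence that leaves every compact subset. We pass to subsequences without changing notation.
\end{definition}

\subsection{The equations on a flat torus}

Here $R$ is constant and $G$ is an even function of the difference of its arguments. Off the lattice $G_{z\bar z}=\kappa:=\pi/V$. Hence
\[
G_z=\kappa\bar z-\zeta(z),
\]
where $\zeta$ is odd and meromorphic, has simple poles of residue $1$ on $\Lambda$, and has an elliptic derivative. We take $z_N=w_N=0$ and set
\[
M(z)=\sum_j\Gamma_jz_j,\qquad \ell_k(z)=\kappa\big(\Gamma z_k-M(z)\big),\qquad h_k(z)=\sum_{j\ne k}\Gamma_j\zeta(z_k-z_j).
\]
The functions
\begin{equation}\label{eq:v}
v_k(z):=\frac1{\Gamma_k}\frac{\partial H}{\partial z_k}=\sum_{j\ne k}\Gamma_jG_z(z_k-z_j)=\overline{\ell_k(z)}-h_k(z)
\end{equation}
are single-valued on the collision-free part of $X^{N-1}$. With $\bar h_k(w)=\overline{h_k(\bar w)}$, a complex continuum satisfies
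\begin{equation}\label{eq:torus}
\ell_k(w)=h_k(z),\qquad \ell_k(z)=\bar h_k(w),\qquad k=1,\dots,N.
\end{equation}

\subsection{The equations on a hyperbolic surface}

Choose a nonconstant meromorphic function $x$ on $X$, and let $B_0$ be the set of zeros and poles of $dx$. Choose points $o_1,\dots,o_g\notin B_0$ and a basis $\phi_1dx,\dots,\phi_gdx$ of the holomorphic forms with $\phi_a(o_b)=\delta_{ab}$. Put
\[
X'=X\setminus(B_0\cup\{o_1,\dots,o_g\}).
\]
These choices can be made so that $X'$ contains any given finite set. When a continuum is given, we arrange that all $p_k(0)$ lie in $X'$.

Off $B_0$ we use $x$ as a local coordinate, and the subscript $x$ denotes $\partial/\partial x$. The metric is $\varrho\,|dx|^2$ with $\varrho=|z_x|^2/(\Im z)^2$. Define
\begin{gather}
\eta=-\frac12(\log\varrho)_x=\frac{z_x}{z-\bar z}-\frac{z_{xx}}{2z_x},\qquad
P(p,p')=G_x(p,p')+\frac{\eta(p)}{g-1},\label{eq:eta}\\
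U_a(p')=P(o_a,p'),\qquad S(p,p')=P(p,p')-\sum_a\phi_a(p)U_a(p'),\notag
\end{gather}
where $G_x$ is the derivative in the first argument. The next lemma separates the algebraic part of the equations from the rest. It is proved in the Appendix.

\begin{lemma}\label{lem:green}
\begin{enumerate}
\item[(i)] For $p'\in X'$, the form $P(\cdot,p')\,dx$ is meromorphic and has purely imaginary periods. Its poles are simple and lie at $p'$ and on $B_0$. The residues are $-1$ and $\ord(dx)/(2g-2)$ respectively.
\item[(ii)] The forms $\alpha_a=\partial U_a$ and $\beta_a=\partial\bar U_a$ are meromorphic on $X$ and regular on $X'$.
\item[(iii)] $S$ is a rational function on $X\times X$, regular at pairs of distinct points of $X'$. The restriction $S_0$ of $S(p,p')+1/(x(p)-x(p'))$ to the diagonal is rational on $X$ and regular on $X'$.
\item[(iv)] A configuration $p=(p_1,\dots,p_N)$ in $X'$ is an equilibrium if and only if
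\begin{equation}\label{eq:hyp}
\frac{c_k}{g-1}\,\eta(p_k)=T_k(p,u),\qquad k=1,\dots,N,
\end{equation}
where $u_{aj}=U_a(p_j)$ and
\[
T_k(p,u)=\sum_{j\ne k}\Gamma_jS(p_k,p_j)+\Gamma_kS_0(p_k)+\sum_{a=1}^g\sum_{j=1}^N\Gamma_j\phi_a(p_k)\,u_{aj}.
\]
\end{enumerate}
\end{lemma}

We also need the uniformizing equation. Let $Q=-\frac12\{z,x\}$, where the braces denote the Schwarzian derivative. This is a rational function on $X$, regular off $B_0$. The column $\psi=z_x^{-1/2}(1,z)^T$ satisfies $\psi_{xx}=Q\psi$. Thus the matrix $F=(\psi,\psi_x)$ satisfies
\begin{equation}\label{eq:F}
\det F=1,\qquad F_x=FA,\qquad A=\begin{pmatrix}0&Q\\1&0\end{pmatrix}.
\end{equation}
Since $\psi_x=-\frac{z_{xx}}{2z_x}\psi+z_x^{1/2}(0,1)^T$, formula \eqref{eq:eta} gives
\begin{equation}\label{eq:col}
\psi_x-\eta\psi=\frac{z_x^{1/2}}{\bar z-z}\,(1,\bar z)^T.
\end{equation}

\section{Rules for a complex continuum}\label{sec:rules}

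Let $\Omega$ be the space of K\"ahler differentials of the field $\cM$ over $\C$. We write $\dd$ for the universal derivation and for its extension to exterior forms. It obeys the chain rule for algebraic functions, but not for transcendental ones. Elements of $\cM$ are algebraically independent over $\C$ exactly when their differentials are linearly independent over $\cM$. For a subfield $K$ finitely generated over $\C$, the space $\Omega_{K/\C}\otimes_K\cM$ is identified with the $\cM$-span $\Omega_K$ of $\dd K$. Its dimension is $\td K$, the transcendence degree over $\C$.

Let $\iota$ be contraction with the derivation $d/dt$, so that $\iota\,\dd f=df/dt$.

\begin{definition}[Null form]
A form $\theta\in\Omega$ is null if $\iota\theta=0$ and $\iota\,\dd\theta=0$.
\end{definition}

The first rule is Ax's lemma \cite{Ax}.

\begin{arule}\label{r:ax}
Let $K\ne\C$ be finitely generated, and let $\theta_1,\dots,\theta_r\in\Omega_K$ be null forms, linearly independent over $\C$. Then they are linearly independent over $\cM$, and $r<\td K$.
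\end{arule}

\begin{proof}
The Lie derivative $\mathcal L=\iota\dd+\dd\iota$ kills each $\theta_i$, so $\mathcal L(f\theta_i)=(df/dt)\theta_i$. Take a shortest nontrivial relation $\sum f_i\theta_i=0$, with one coefficient equal to $1$. Applying $\mathcal L$ gives a shorter relation, which must be trivial. So all $f_i$ are constant, a contradiction. Finally, the $\theta_i$ lie in the kernel of $\iota$ on $\Omega_K$, and this is a proper subspace because $K\ne\C$.
\end{proof}

The next two rules replace the principle, basic in \cite{AK,YZ}, that a nonconstant polynomial on an affine variety blows up along some singular sequence.

\begin{arule}\label{r:flat}
Let $Y$ be an irreducible subvariety of an abelian variety, and $Y^\circ$ a nonempty smooth Zariski open subset of $Y$. Let $\alpha,\beta$ be holomorphic $1$-forms on the abelian variety. If $\alpha+\bar\beta=df$ on $Y^\circ$ for a smooth function $f$, then $\alpha$ and $\beta$ restrict to zero on $Y^\circ$.
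\end{arule}

\begin{proof}
Take a resolution $\tilde Y\to Y$ that is an isomorphism over $Y^\circ$. On a small ball in $\tilde Y$ the form $\alpha+\bar\beta$ has a primitive, and the part of the ball lying in $Y^\circ$ is connected. So $f$ extends to a pluriharmonic function on the compact manifold $\tilde Y$. It is therefore constant. Now separate $\alpha+\bar\beta=0$ into types.
\end{proof}

\begin{arule}\label{r:hyp}
Let $\tilde Z$ be the universal cover of a compact Riemann surface $Z$. Suppose that holomorphic maps $z:\tilde Z\to\mathbb H^+$ and $w:\tilde Z\to\mathbb H^-$ are equivariant for the same homomorphism $\pi_1(Z)\to PSL_2(\R)$. Then both are constant.
\end{arule}

\begin{proof}
The function $\log|z-w|^2-\log\Im z-\log|\Im w|$, which is Calabi's diastasis \cite{Cal} up to normalization, descends to $Z$. It is subharmonic, hence constant. But its Laplacian is positive wherever $dz\ne0$ or $dw\ne0$.
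\end{proof}

The last rule is classical.

\begin{arule}\label{r:ric}
For $g\ge2$, the equation $\xi_x+\xi^2=Q$ has no solution algebraic over $\C(X)$. The same is true for the conjugate equation on $\bar X$.
\end{arule}

\begin{proof}
A local solution is the logarithmic derivative of $(a+bz)z_x^{-1/2}$ for a unique $[a:b]\in\mathbb P^1$. An algebraic solution has finitely many branches, so it gives a finite orbit of $\Pi$ on $\mathbb P^1$. A cocompact Fuchsian group has none.
\end{proof}

\section{Constraints on a continuum}\label{sec:con}

\subsection{Flat tori}

Given a continuum, let $Y\subset X^{N-1}\times\bar X^{N-1}$ be the Zariski closure of the complex continuum. It is irreducible, of positive dimension, and its function field $K$ embeds in $\cM$. The following statement belongs to the circle of independence theorems for Weierstrass functions of Brownawell and Kubota \cite{BrK}. We prove it directly.

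\begin{proposition}\label{prop:torus}
The restrictions to $Y$ of the $2N$ forms $\ell_k(dz)$, $\ell_k(dw)$ span a complex vector space of dimension less than $\dim Y$.
\end{proposition}

\begin{proof}
Since $\zeta'$ is elliptic,
\[
\theta_k=\ell_k(dw)-dh_k(z),\qquad \theta_k'=\ell_k(dz)-d\bar h_k(w)
\]
are closed rational $1$-forms on $X^{N-1}\times\bar X^{N-1}$, regular away from collisions. By \eqref{eq:torus} they vanish along the complex continuum. Their restrictions to $Y$ are thus null forms in $\Omega_K$. By Rule \ref{r:ax}, these span a complex vector space of dimension less than $\dim Y$.

Let $Y^\circ$ be the set of smooth points of $Y$ with no collision among the $z_k$ and none among the $w_k$. On $Y^\circ$, formula \eqref{eq:v} gives
\[
\theta_k=\ell_k(dw)-\overline{\ell_k(dz)}+d\,v_k(z),\qquad
\theta_k'=\ell_k(dz)-\overline{\ell_k(dw)}+d\,\overline{v_k(\bar w)}.
\]
The functions $v_k$ are single-valued. So, by Rule \ref{r:flat}, a relation $\sum(a_k\theta_k+b_k\theta_k')=0$ on $Y$ with constant coefficients implies $\sum(a_k\ell_k(dw)+b_k\ell_k(dz))=0$ on $Y$. The span in the statement is therefore a quotient of the span of the $\theta_k,\theta_k'$.
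\end{proof}

\subsection{Hyperbolic surfaces}

Let $t\mapsto(p_1,\dots,p_N)$ be any nonconstant real analytic arc in $(X')^N$. Put
\[
x_k=x(p_k),\qquad \eta_k=\eta(p_k),\qquad u_{aj}=U_a(p_j),
\]
all regarded in $\cM$. Let $K_0$ be the field generated over $\C$ by the elements $f(p_k)$ and their conjugates, where $f\in\C(X)$ is regular at $p_k(0)$. It is a finite extension of $\C(x_1,\bar x_1,\dots,x_N,\bar x_N)$. Let $K_1$ be generated over $K_0$ by all $u_{aj}$ and $\bar u_{aj}$.

Write $\alpha_{aj}=(\alpha_a/dx)(p_j)$ and $\beta_{aj}=(\beta_a/dx)(p_j)$. These are algebraic over $\C(x_j)$, and $dU_a=\alpha_a+\bar\beta_a$. Hence the forms
\begin{equation}\label{eq:ab}
\dd u_{aj}-\alpha_{aj}\,\dd x_j-\bar\beta_{aj}\,\dd\bar x_j,\qquad
\dd\bar u_{aj}-\beta_{aj}\,\dd x_j-\bar\alpha_{aj}\,\dd\bar x_j
\end{equation}
are closed and null. They lie in $\Omega_{K_1/\C}$.

\begin{proposition}\label{prop:hyp}
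Let $\mathcal O$ be a set of indices such that $\eta_k\in K_1$ for all $k\in\mathcal O$. Then there is a $\C$-derivation $\delta:K_1\to K_1$ with the following properties.
\begin{enumerate}
\item[(i)] All the forms \eqref{eq:ab} vanish on $\delta$.
\item[(ii)] $\delta x_k=\delta\bar x_k=0$ for all $k\in\mathcal O$.
\item[(iii)] $\delta x_k\ne0$ or $\delta\bar x_k\ne0$ for some $k$.
\end{enumerate}
In particular $\mathcal O\ne\{1,\dots,N\}$.
\end{proposition}

\begin{proof}
For each $k\in\mathcal O$ with $p_k$ nonconstant, take two symbols $k$ and $\bar k$. Let $\mathcal I$ be the set of these symbols; it may be empty. Put $Q_k=Q(p_k)$, $A_k=A(p_k)$ and $F_k=F(p_k)$, with a local branch of $F$. Let $x_{\bar k},Q_{\bar k},A_{\bar k},F_{\bar k}$ be the conjugates. Let $K$ be generated over $K_1$ by the entries of all $F_i$, $i\in\mathcal I$.

Define traceless matrices of forms $\Theta_i$ by
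\begin{equation}\label{eq:Theta}
\dd F_i=\Theta_iF_i+F_iA_i\,\dd x_i .
\end{equation}
By \eqref{eq:F} we have $\iota\Theta_i=0$. Since $Q_i$ is algebraic over $\C(x_i)$, we have $\dd A_i\wedge\dd x_i=0$. Applying $\dd$ to \eqref{eq:Theta} now gives $\dd\Theta_i=\Theta_i\wedge\Theta_i$. So the entries of $\Theta_i$ are null forms in $\Omega_K$.

Let $\theta_1,\dots,\theta_m$ be a basis of the complex span of the forms \eqref{eq:ab}. Collect the $\Theta_i$ and these $m$ forms into one form $\Theta$ with values in the Lie algebra $\mathfrak{sl}_2^{\,\mathcal I}\oplus\C^m$, whose last summand is abelian. Write
\[
\Theta=\sum_{l=1}^r e_l\,\vartheta_l,
\]
where the $\vartheta_l$ are a basis of the complex span of the entries of $\Theta$. The constant vectors $e_l$ are linearly independent. Let $\mathfrak h$ be their span. By Rule \ref{r:ax}, the $\vartheta_l$ are independent over $\cM$, and
\begin{equation}\label{eq:lower}
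\dim\mathfrak h<\td K .
\end{equation}
We have $\sum e_l\,\dd\vartheta_l=\sum_{l<l'}[e_l,e_{l'}]\,\vartheta_l\wedge\vartheta_{l'}$, and the $\vartheta_l\wedge\vartheta_{l'}$ are independent. Hence $\mathfrak h$ is a Lie subalgebra. It projects onto $\C^m$, by the choice of $\theta_1,\dots,\theta_m$.

\medskip\noindent\textbf{Step 1: $\mathfrak h$ projects onto each factor $\mathfrak{sl}_2$.}
A proper subalgebra of $\mathfrak{sl}_2$ is solvable. So if the claim fails for $i$, there are a nonzero constant row $b$ and a form $\vartheta$ with $b\Theta_i=\vartheta b$. By \eqref{eq:Theta}, the row $(y_1,y_2)=bF_i$ satisfies
\[
\dd y_1=y_1\vartheta+y_2\,\dd x_i,\qquad \dd y_2=y_2\vartheta+Q_iy_1\,\dd x_i .
\]
Here $y_1\ne0$, since otherwise $y_2=0$ too. For $\xi=y_2/y_1$ we get $\dd\xi=(Q_i-\xi^2)\,\dd x_i$. Thus $\xi$ is algebraic over $\C(x_i)$ and solves the Riccati equation. This contradicts Rule \ref{r:ric}.

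\medskip\noindent\textbf{Step 2: classes of symbols.}
Let $\mathfrak s$ be the projection of $\mathfrak h$ to $\mathfrak{sl}_2^{\,\mathcal I}$. By Step 1 its radical maps to zero in every factor, so $\mathfrak s$ is semisimple. Each projection $\mathfrak s\to\mathfrak{sl}_2$ is an isomorphism on one simple ideal and kills the others. Say that two symbols are in the same \emph{class} if they select the same ideal, and let $\mu$ be the number of classes. Then $\dim\mathfrak s=3\mu$. Since $[\mathfrak h,\mathfrak h]=\mathfrak s\oplus0$, we obtain
\begin{equation}\label{eq:dimh}
\dim\mathfrak h=3\mu+m .
\end{equation}

Let $i,j$ be in the same class. Automorphisms of $\mathfrak{sl}_2$ are inner, so $\Theta_j=\gamma\Theta_i\gamma^{-1}$ for some $\gamma\in SL_2(\C)$. Define $C$ by
\begin{equation}\label{eq:C}
F_j=\gamma F_iC .
\end{equation}
From \eqref{eq:Theta} we get $\dd C=CA_j\,\dd x_j-A_iC\,\dd x_i$. So the entries of $C$ are algebraic over $\C(x_i,x_j)$. Suppose that $x_i,x_j$ are algebraically independent. Then $C$ is an algebraic function of two variables with $\partial C/\partial x_j=CA_j$. Fix a generic value of $x_i$. The ratio of the entries in a row of $C$ then contradicts Rule \ref{r:ric}. Therefore \emph{$x_j$ and the entries of $C$ are algebraic over $\C(x_i)$}. In particular,
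\begin{equation}\label{eq:x}
\td\C(x_k,\bar x_k: k\in\mathcal O)\le\mu .
\end{equation}

\medskip\noindent\textbf{Step 3: $\td K\le\td K_1+2\mu$.}
Let $L$ be an algebraic closure of $K_1$, inside an algebraic closure of $\cM$. By Step 2, matrices $F_i$ of one class generate the same field over $L$.

For $k\in\mathcal O$ with $p_k$ nonconstant, put $E_k=\left(\begin{smallmatrix}1&-\eta_k\\0&1\end{smallmatrix}\right)$. By hypothesis, $E_k$ and $\bar E_k$ have entries in $K_1$. By \eqref{eq:col}, the columns of $F_kE_k$ are multiples of $(1,z_k)^T$ and $(1,w_k)^T$. The columns of $F_{\bar k}\bar E_k$ are multiples of the same vectors in the opposite order. Hence, for some $\chi_k\in\cM$,
\begin{equation}\label{eq:link}
F_{\bar k}\bar E_k=F_kE_k\begin{pmatrix}0&-\chi_k^{-1}\\ \chi_k&0\end{pmatrix}.
\end{equation}

Draw a diagram whose vertices are the classes, with an edge joining the classes of $k$ and $\bar k$ for each such $k$. It suffices to show that a connected component with $n$ vertices generates a field of transcendence degree at most $2n$ over $L$.

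\emph{Case 1: $n\ge2$.} One vertex contributes at most $3$. By \eqref{eq:link}, each further vertex along a spanning tree adds at most $1$. The total is at most $n+2\le2n$.

\emph{Case 2: $n=1$.} The class contains some $k$ together with $\bar k$, so $F_{\bar k}=\gamma F_kC$ as in \eqref{eq:C}. Suppose that $F_k$ has transcendence degree $3$ over $L$. Let $b$ be the first column of $C$, and let $b'=(-\eta_k,1)^T$. Both are nonzero vectors in $L^2$. The first column of \eqref{eq:link} gives
\[
\det(\gamma F_kb,\;F_kb')=0 .
\]
As $F_k$ is a generic point of $SL_2$ over $L$, this equation holds with any $\Phi\in SL_2(L)$ in place of $F_k$. If $b,b'$ were independent, we could fix $\Phi b$ and vary the direction of $\Phi b'$, which is impossible. So $b$ and $b'$ are parallel. Then every vector is an eigenvector of $\gamma$. Thus $\gamma=\pm I$, and after changing the sign of $C$ if necessary,
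\begin{equation}\label{eq:same}
F_{\bar k}=F_kC .
\end{equation}

The elements $f(p_k)$ with $f\in\C(X)$, their conjugates, and the entries of $C$ generate a field of transcendence degree one. It is the function field of a compact Riemann surface $Z$ with nonconstant holomorphic maps to $X$ and $\bar X$. Lift these to $z:\tilde Z\to\mathbb H^+$ and $w:\tilde Z\to\mathbb H^-$, extending $z_k$ and $w_k$. The identity \eqref{eq:same} holds on an open subset of $Z$. Continue it along a loop that avoids the finitely many singular points of its terms. The matrix $C$ returns to itself. If $z$ returns as $(a_{11}z+a_{12})/(a_{21}z+a_{22})$, with determinant one, then $F_k$ is multiplied on the left by $\pm\left(\begin{smallmatrix}a_{22}&a_{21}\\a_{12}&a_{11}\end{smallmatrix}\right)$. The same rule relates $w$ and $F_{\bar k}$. So $z$ and $w$ have the same monodromy, contrary to Rule \ref{r:hyp}. This completes Step 3.

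\medskip\noindent\textbf{Step 4: the derivation.}
By \eqref{eq:lower}, \eqref{eq:dimh} and Step 3, we have $\td K_1>\mu+m$. By \eqref{eq:x}, the forms \eqref{eq:ab} and the $\dd x_k,\dd\bar x_k$ with $k\in\mathcal O$ span a subspace of $\Omega_{K_1/\C}$ of dimension at most $\mu+m$. So a nonzero derivation $\delta$ of $K_1$ satisfies (i) and (ii). If it killed all $x_k$ and $\bar x_k$, it would vanish on $K_0$, and by (i) on $K_1$. This proves (iii).
\end{proof}

\section{Finiteness of equilibria with $\prod_k c_k\ne0$}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Positive circulations have all $c_k>0$, so we prove the general statement. Suppose that there are infinitely many equilibria. Lemma \ref{lem:arc} gives a continuum.

\textbf{Case 1: $g=1$.} Here $\Gamma\ne0$ and $\ell_k(z)-\ell_N(z)=\kappa\Gamma z_k$. So the span of the forms $\ell_k(dz),\ell_k(dw)$ contains all $dz_k$ and $dw_k$. These generate the cotangent space of $Y$ at a smooth point. The span of their restrictions therefore has dimension at least $\dim Y$, contrary to Proposition \ref{prop:torus}.

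\textbf{Case 2: $g\ge2$.} By Lemma \ref{lem:green}, the right side of \eqref{eq:hyp} belongs to $K_1$. Since $c_k\ne0$, we get $\eta_k\in K_1$ for every $k$, contrary to Proposition \ref{prop:hyp}.
\end{proof}

\begin{corollary}\label{cor:uniform}
For each $N$ there is a constant $C_N$ such that $N$ vortices with nonzero circulations and $\Gamma\ne0$ have at most $C_N$ equilibria, on any flat torus.
\end{corollary}

\begin{proof}
We check in the Appendix that the normalized equilibria form a family definable in $\R_{\mathrm{an},\exp}$, with the torus and the circulations as parameters. This structure is o-minimal \cite{DM}. In an o-minimal structure the finite members of a definable family have bounded cardinality. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{corollary}
For every $N\ge2$, the Green energy $\sum_{j<k}G(p_j,p_k)$ has finitely many critical points, modulo translations if $g=1$. In particular it has finitely many minimizers.
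\end{corollary}

\begin{proof}
For $g=1$ this is Theorem \ref{thm:main}. For $g\ge2$, Lemma \ref{lem:arc} holds with the same proof, and the equations are
\[
\frac{N-1}{g-1}\,\eta(p_k)=\sum_{j\ne k}P(p_k,p_j).
\]
Along a continuum the right sides lie in $K_1$, contrary to Proposition \ref{prop:hyp}.
\end{proof}

\section{Finiteness of equilibria with $\prod_k c_k=0$}\label{sec:exc}

Theorem \ref{thm:exc} follows from Theorem \ref{thm:main}, Theorems \ref{thm:g1} and \ref{thm:g2}, and the examples in Subsection \ref{sub:ex}.

\subsection{Finiteness with $g=1$ and $\Gamma=0$}

For a set $J$ of indices, put $L_J=\sum_{j<k,\ j,k\in J}\Gamma_j\Gamma_k$. The role of these numbers in collisions is familiar from the plane \cite{ON87}.

\begin{theorem}\label{thm:g1}
Suppose that $g=1$, $\Gamma=0$, and $L_J\ne0$ whenever $|J|\ge2$. Then there are finitely many equilibria.
\end{theorem}

\begin{proof}
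Suppose that there is a continuum. Let $Y_1\subset X^{N-1}$ be the Zariski closure of its $z$-part, and $Y_1^*$ the collision-free part of $Y_1$. Then $Y\subset Y_1\times\bar Y_1$, and $Y$ projects onto both factors.

All $\ell_k$ are now equal to $-\kappa M$. So $v_k-v_l=h_l-h_k$ is a rational function on $X^{N-1}$. It vanishes on the continuum, hence on $Y_1$. Thus on $Y_1^*$ the $v_k$ have a common value $v$. Locally the $h_k$ have a common value $h$, and
\[
v=-\kappa\bar M-h .
\]

\textbf{Step 1: singular sequences.} Take a singular sequence in $Y_1^*$. The smallest mutual distance $\epsilon$ tends to zero. After extraction, it is attained by a fixed pair containing an index $k_0$. We may also assume that there is a set $J$ such that $\operatorname{dist}(p_k,p_{k_0})/\epsilon$ is bounded for $k\in J$ and tends to infinity for $k\notin J$. Then $|J|\ge2$. Choose lifts with $z_k-z_{k_0}=O(\epsilon)$ for $k\in J$.

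Near $0$ we have $G_z=-1/z+O(1)$. For $k\in J$, the vortices outside $J$ contribute $o(1/\epsilon)$ to $v_k$. Therefore
\[
\sum_{k\in J}\Gamma_k(z_k-z_{k_0})\,v_k=-L_J+o(1).
\]
The left side is $O(\epsilon|v|)$, so $v\to\infty$. Hence the fibers of $v$ on $Y_1^*$ are compact.

\textbf{Step 2: $Y_1$ is a curve on which $dM\neq0$.} The function $\sum_{j<k}G(z_j-z_k)$ is strictly plurisubharmonic off the collisions, since its Levi form is $\kappa\sum_{j<k}|dz_j-dz_k|^2$. Take a point where it is largest on a nonempty fiber of $v$. Near this point $(h,M)$ is a holomorphic map on $Y_1^*$, and its fiber through the point lies in the fiber of $v$. By the maximum principle, the point is isolated in the fiber of $(h,M)$. So $(h,M)$ has rank $\dim Y_1$ at generic nearby points.

On the other hand, the form
\[
\sum_k\Gamma_kh_k\,dz_k=\sum_{j<k}\Gamma_j\Gamma_k\,\zeta(z_k-z_j)\,d(z_k-z_j)
\]
is closed, and it restricts to $h\,dM$ on $Y_1^*$. So $dh\wedge dM=0$ there. It follows that $\dim Y_1=1$, and that the rational forms $dh$ and $dM$ do not both vanish on $Y_1$. If $dM$ vanished, then $M$ would be constant on the real continuum. So would $h$, because $v=0$ there, and then $dh$ would vanish on $Y_1$ too. Thus $dM\ne0$ on $Y_1$.

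\textbf{Step 3: conclusion.} Either $Y$ is a curve or $Y=Y_1\times\bar Y_1$. In both cases $M(dz)$ and $M(dw)$ span a space of dimension at least $\dim Y$. This contradicts Proposition \ref{prop:torus}.
\end{proof}

\subsection{Finiteness with $g\ge2$ and some $c_k=0$}

In this case some vortices are zeros of a solution of a Fuchsian equation. This device goes back to Stieltjes. Scherbak and Varchenko \cite{SV} used it in genus zero to describe lines of critical points. For related finiteness and discreteness theorems on equations with unitary or real monodromy, see Eremenko \cite{Er}, Tan \cite{Tan}, and Dimakis and Wentworth \cite{DW}. We do not use those results.

\begin{theorem}\label{thm:g2}
Suppose that $g\ge2$, that some $c_k$ vanishes, and that there are infinitely many equilibria. Then the conclusion of Theorem \ref{thm:exc}(b) holds.
\end{theorem}

\begin{proof}
Number the vortices so that $c_k=0$ exactly for $k\le n$. These vortices all have circulation $\Gamma/(1-g)$. After scaling,
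\[
\Gamma_1=\dots=\Gamma_n=1,\qquad \Gamma=1-g .
\]

\textbf{Step 1: a complex family in which only the first $n$ vortices move.}
Take a continuum. By \eqref{eq:hyp}, we have $\eta_k\in K_1$ for $k>n$, and $T_k(p,u)=0$ in $K_1$ for $k\le n$. Apply Proposition \ref{prop:hyp} with $\mathcal O=\{n+1,\dots,N\}$.

Choose a smooth affine variety $W$ with function field $K_1$. Shrink it so that $\delta$ is a regular vector field, the $u_{aj}$ and $\bar u_{aj}$ are regular functions, and the map $W\to X^N\times\bar X^N$ is regular. We also require that both components of this map be configurations of distinct points of $X'$. Take a local holomorphic integral curve of $\delta$, with parameter $s$, through a point where some $\delta x_k$ or $\delta\bar x_k$ is nonzero.

Along it, let $p(s)$ and $p'(s)$ be the two configurations, both regarded in $X^N$. Let $u_{aj}(s)$ and $\overline{u'_{aj}(s)}$ be the values of $u_{aj}$ and $\bar u_{aj}$. Thus $(p,u)$ is holomorphic in $s$, and $(p',u')$ is antiholomorphic. From now on these letters refer to the new family. The points $p_j,p_j'$ with $j>n$ are constant, and
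\begin{gather}
T_k(p,u)=T_k(p',u')=0\qquad(k\le n),\label{eq:T}\\
du_{aj}=p_j^*\alpha_a+\overline{(p_j')^*\beta_a},\qquad
du_{aj}'=(p_j')^*\alpha_a+\overline{p_j^*\beta_a}.\label{eq:du}
\end{gather}
These conditions are unchanged if we exchange $(p,u)$ with $(p',u')$ and replace $s$ by $\bar s$. So we may assume that the divisor $D_s=p_1(s)+\dots+p_n(s)$ is not constant. Define $D_s'$ similarly.

\textbf{Step 2: two families of meromorphic forms.}
Consider the rational function
\[
\nu_s=-\sum_{j=1}^N\Gamma_j\Big(S(\cdot,p_j(s))+\sum_au_{aj}(s)\,\phi_a\Big)
\]
on $X$, and define $\nu_s'$ from $(p',u')$ in the same way. By Lemma \ref{lem:green}, the form $\nu_s\,dx$ has only simple poles. Its residues are $\Gamma_j$ at $p_j(s)$ and $\frac12\ord(dx)$ on $B_0$. For $k\le n$, equation \eqref{eq:T} says that
\[
\nu_s=\frac1{x-x(p_k)}+O\big(x-x(p_k)\big)
\]
near $p_k=p_k(s)$. Hence $(\nu_s)_x+\nu_s^2$ is regular at $p_k$. So this function and its primed analogue are holomorphic outside the fixed finite set
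\[
B=B_0\cup\{p_j,p_j':j>n\}.
\]

Put $\omega_s=(\nu_s-\nu_0)\,dx$ and $\omega_s'=(\nu_s'-\nu_0')\,dx$. They have simple poles, with residue divisors $D_s-D_0$ and $D_s'-D_0'$. Let $\gamma$ be a loop in $X'$ avoiding all $p_j(0)$ and $p_j'(0)$. We claim that, for small $s$,
\begin{equation}\label{eq:per}
\oint_\gamma\omega_s+\overline{\oint_\gamma\omega_s'}=0 .
\end{equation}
For $y\in X'\setminus\gamma$ let $\sigma(y)=\oint_\gamma S(\cdot,y)\,dx$, and let $\varpi_a=\oint_\gamma\phi_a\,dx$. By Lemma \ref{lem:green}(i), the function $\sigma+\sum\varpi_aU_a$ has zero real part. Applying $\partial$ gives
\[
d\sigma+\sum_a(\varpi_a\alpha_a+\bar\varpi_a\beta_a)=0 .
\]
Together with \eqref{eq:du}, this shows that
\[
\sigma(p_j)+\sum_a\varpi_au_{aj}+\overline{\sigma(p_j')+\sum_a\varpi_au_{aj}'}
\]
is independent of $s$. Multiplying by $-\Gamma_j$ and summing over $j$ proves \eqref{eq:per}.

\textbf{Step 3: the global family.}
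Let $\mathcal N$ be the set of meromorphic forms $\omega$ on $X$ with at most simple poles and residue divisor $D-D_0$, where $D$ is any effective divisor of degree $n$. It is a holomorphic affine bundle over the compact manifold $\operatorname{Sym}^nX$, modeled on the space of holomorphic forms. Sums of normalized differentials of the third kind give local holomorphic sections. For $\omega\in\mathcal N$ put
\[
q_\omega=\nu_x+\nu^2,\qquad \nu=\nu_0+\omega/dx .
\]
Define $\mathcal N'$ and $q'_{\omega'}$ from $D_0'$ and $\nu_0'$, and give $\mathcal N'$ the conjugate complex structure.

Let $\mathcal Z\subset\mathcal N\times\mathcal N'$ consist of the pairs $(\omega,\omega')$ such that $q_\omega$ and $q'_{\omega'}$ are holomorphic on $X\setminus B$ and
\begin{equation}\label{eq:hol}
\exp\Big(\oint_\gamma\omega+\overline{\oint_\gamma\omega'}\Big)=1\qquad\text{for all }\gamma\in H_1(X,\Z).
\end{equation}
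The left side of \eqref{eq:hol} is a well-defined holomorphic function, because the residues are integers. The pole orders of $q_\omega$ and $q'_{\omega'}$ on $B$ are bounded independently of $\omega,\omega'$. So the conditions on $q_\omega$ and $q'_{\omega'}$ say locally that certain Laurent coefficients on fixed small circles vanish. Hence $\mathcal Z$ is a closed analytic subset.

By Cauchy's formula, $q_\omega(y)$ and $\overline{q'_{\omega'}(y)}$ are holomorphic functions on $\mathcal Z$ for each $y\notin B$. By Step 2, $s\mapsto(\omega_s,\omega_s')$ is a holomorphic curve in $\mathcal Z$. Let $\mathcal Z_0$ be an irreducible component containing it.

\textbf{Step 4: singular sequences.}
Take a singular sequence $(\omega_i,\omega_i')$ in $\mathcal Z$. Extract so that the corresponding divisors $D$ and $D'$ converge. Relative to local sections, the pair is then given by two holomorphic forms, and the larger of their norms, $\lambda_i$, tends to infinity. Extract again so that
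\[
\omega_i/\lambda_i\to\alpha,\qquad \omega_i'/\lambda_i\to\alpha'
\]
locally uniformly off a finite set. Here $\alpha,\alpha'$ are holomorphic forms, not both zero.

Taking moduli in \eqref{eq:hol} shows that all periods of $\alpha+\alpha'$ are purely imaginary. Thus $\alpha'=-\alpha\ne0$. Consequently $q_{\omega_i}/\lambda_i^2$ and $q'_{\omega'_i}/\lambda_i^2$ have the same limit $(\alpha/dx)^2$ off a finite set. By the maximum principle they converge to it on all of $X\setminus B$.

Fix distinct points $y_1,\dots,y_{2g-1}\notin B$, independent of the sequence, and consider the holomorphic function
\[
\mathcal P=\sum_{l}q_\omega(y_l)\,\overline{q'_{\omega'}(y_l)}
\]
on $\mathcal Z$. Since $\alpha$ has at most $2g-2$ zeros,
\[
\mathcal P(\omega_i,\omega_i')/\lambda_i^4\longrightarrow\sum_l|(\alpha/dx)(y_l)|^4>0 .
\]
Therefore $\Re\mathcal P\to+\infty$ along every singular sequence. So $\Re\mathcal P$ has a minimum on $\mathcal Z_0$, and $\mathcal P$ is constant there by the maximum principle. It follows that $\mathcal Z_0$ has no singular sequence, that is, it is compact. Each $q_\omega(y)$ is then constant on $\mathcal Z_0$. We conclude that
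\[
q=(\nu_s)_x+\nu_s^2
\]
does not depend on $s$.

\textbf{Step 5: the circulations.}
The functions $\varphi_s=\exp\int\nu_s\,dx$ solve $\varphi_{xx}=q\varphi$ on $X\setminus B$. Each spans a line invariant under monodromy, because $\nu_s$ is single-valued. Since $D_s$ moves, there are infinitely many such lines. So the monodromy is scalar.

Take $s$ with $D_s\ne D_0$. Then $f=\varphi_s/\varphi_0$ is single-valued and $d\log f=\omega_s$. Hence $f$ is a nonconstant meromorphic function on $X$ with divisor $D_s-D_0$. Its poles are simple. The Wronskian of $\varphi_0$ and $\varphi_s$ is a nonzero constant, so $f_x$ is a constant multiple of $\varphi_0^{-2}$. Thus $d\log f_x=-2\nu_0\,dx$. The residue of the left side at any point is $\ord(df)-\ord(dx)$. Comparing with the residues in Step 2, we find
\[
\operatorname{div}(df)=\sum_{j=1}^N(-2\Gamma_j)\,p_j(0).
\]

This is the first assertion of (b). The function $f$ has degree $n\ge2$. The zeros of $df$ therefore have orders $m_j\le n-1$, and $\sum m_j=2n+2g-2$. Hence $(N-n)(n-1)\ge2n+2g-2$, that is,
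\[
(N-n-2)(n-1)\ge2g .
\]
The two factors are positive and add up to $N-3$. So $N-3\ge\sqrt{8g}$.
\end{proof}

\subsection{Continua with exceptional circulations}\label{sub:ex}

\begin{proposition}
Let $f:X\to\mathbb P^1$ be a Galois branched covering. Put a vortex of circulation $e-1$ at each point of ramification index $e\ge2$, and a vortex of circulation $-2$ at each point of an unramified fiber. The result is an equilibrium, for every choice of the fiber.
\end{proposition}

\begin{proof}
The deck transformations are isometries, and they preserve the configuration with its circulations. A ramification point is fixed by a nontrivial rotation, so the gradient of $H$ with respect to that vortex vanishes.

After a M\"obius transformation, the chosen fiber is the set of poles of $f$. Then $\operatorname{div}(df)=\sum\Gamma_jp_j$ and $\Gamma=2g-2$. Write the metric as $\varrho\,|dz|^2$. The function $|f'|^2/\varrho$ is globally defined. Comparing Laplacians, with the help of the Gauss--Bonnet formula, gives
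\[
\sum_j\Gamma_jG(\cdot,p_j)=-\log|f'|^2+\log\varrho+\text{const}.
\]
By \eqref{eq:H} and the symmetry of $G$,
\[
\frac1{\Gamma_k}\frac{\partial H}{\partial z_k}=\frac\partial{\partial z}\Big[\sum_j\Gamma_jG(z,p_j)+\Gamma_k\log|z-z_k|^2+\frac{\Gamma_k}2\log\varrho\Big]_{z=z_k}.
\]
For $\Gamma_k=-2$ the bracket is $-\log|(z-z_k)^2f'(z)|^2$ plus a constant. Its derivative at $z_k$ is zero, because $df$ has no residue.
\end{proof}

Moving the fiber gives a continuum, while the ramification points stay fixed. A covering of degree two gives the circulations $(-2,-2,1,\dots,1)$, with $2g+2$ ones. This applies to every torus and every hyperelliptic surface. The curve $y^3=(x^2-1)/(x^2+1)$ has genus two, and $f=x$ gives the seven circulations $(-2,-2,-2,2,2,2,2)$. The proof of Theorem \ref{thm:exc} is complete.

\section{Appendix}

\noindent\emph{Computations for Lemma \ref{lem:green}.}

(i) We have $V=4\pi(g-1)$, so $G_{x\bar x}=\varrho/(4g-4)$ off the diagonal. By \eqref{eq:eta}, $\eta_{\bar x}=-\varrho/4$. Thus $P$ is holomorphic in $p$ away from $p'$ and $B_0$. Moreover,
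\[
P(\cdot,p')\,dx=\partial\Big(G(\cdot,p')-\frac{\log\varrho}{2g-2}\Big).
\]
The function in parentheses is real and single-valued, so the periods are purely imaginary. Up to smooth terms, $G$ is $-\log|z-z'|^2$ near $p'$, and $\log\varrho$ is $-\log|dx/dz|^2$. This gives the poles and residues.

(ii) The Laplacian of $G$ in $p'$ is constant off the diagonal, so $U_a$ is harmonic on $X\setminus\{o_a\}$. Near $o_a$, the function $U_a(p')+1/(x(o_a)-x(p'))$ is smooth. Hence $\partial U_a$ is meromorphic with its only pole at $o_a$, and $\partial\bar U_a$ is holomorphic.

(iii) Let $z'$ be a local coordinate for $p'$. The mixed derivative $G_{z\bar z'}$, taken off the diagonal, extends smoothly across it. It is holomorphic in $z$, because $G_{z\bar z}$ does not depend on $p'$. So $P_{\bar z'}\,dx$ is a holomorphic form in $p$ on all of $X$. It is determined by its values at the $o_a$, which gives $P_{\bar z'}=\sum_a\phi_a\,(U_a)_{\bar z'}$, or $S_{\bar z'}=0$.

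Thus $S$ is holomorphic outside the diagonal and the curves $p\in B_0$ and $p'=o_a$. Locally it becomes bounded after multiplication by powers of the defining functions of these curves. It is therefore meromorphic on $X\times X$, hence rational. The function $S(p,p')+1/(x(p)-x(p'))$ is smooth near the diagonal of $X'$, which gives the statement on $S_0$.

(iv) Write $x'=x(p')$. Then $R=\big[G+\log|x-x'|^2\big]_{p'=p}+\log\varrho$. Since $G$ is symmetric,
\[
\frac12R_x=\Big[G_x+\frac1{x-x'}\Big]_{p'=p}-\eta=S_0+\sum_a\phi_aU_a-\frac g{g-1}\,\eta .
\]
Therefore
\begin{align*}
\frac1{\Gamma_k}\frac{\partial H}{\partial x_k}
&=\sum_{j\ne k}\Gamma_jG_x(p_k,p_j)+\frac{\Gamma_k}2R_x(p_k)\\
&=T_k(p,u)-\frac{(\Gamma-\Gamma_k)+g\Gamma_k}{g-1}\,\eta(p_k),
\end{align*}
and \eqref{eq:hyp} follows. \hfill$\Box$

\bigskip
\noindent\emph{Computations for Corollary \ref{cor:uniform}.}

Up to similarity, $\Lambda=\Z+\tau\Z$ with $|\Re\tau|\le\frac12$ and $|\tau|\ge1$. Every point of $X$ has a lift in the rectangle $|\Re z|\le\frac12$, $|\Im z|\le\frac12\Im\tau$. Put $q=e^{2\pi i\tau}$ and $\xi_\pm=qe^{\pm2\pi iz}$. The product formula for Jacobi's odd theta function gives
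\[
G_z=-2\pi i\,\frac{\Im z}{\Im\tau}-\pi\cot\pi z
+2\pi i\sum_{l\ge0}\Big(\frac{q^l\xi_+}{1-q^l\xi_+}-\frac{q^l\xi_-}{1-q^l\xi_-}\Big).
\]
The series is holomorphic in $(q,\xi_+,\xi_-)$ on the unit polydisc. On the rectangle these three numbers have modulus at most $\frac12$. Since $\Re z$ and $\Re\tau$ are bounded, $G_z$ is built from field operations, the real exponential function and restricted analytic functions.

A difference of two points of the rectangle is brought back into it by $a+b\tau$, with integers $a,b$ from a fixed finite set. Hence the set of all $(\tau,\Gamma_1,\dots,\Gamma_N,z_1,\dots,z_{N-1})$, with the $z_k$ in the rectangle, that represent normalized equilibria is definable in $\R_{\mathrm{an},\exp}$. \hfill$\Box$

\end{document}
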